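\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}
\newtheorem{constr}{Construction}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\eps}{\epsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calV}{\mathcal{V}}
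\newcommand{\proj}[1]{|#1\rangle\langle #1|}

\title{Testing Conditional Independence Given a Quantum System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The paper studies how many copies of an unknown state on $A\otimes B\otimes C$ are needed to decide
whether $A$ and $C$ are independent given $B$, that is, whether the state is a quantum Markov chain.
When all three systems are classical and $A$ and $C$ are bits, the cost is sublinear in the size $d$ of $B$.
When $B$ is quantum, tomography solves the problem with order $d^2$ copies, and the best lower bound
that we know of is of order $d$. We show that the exponent of tomography is optimal.
At a fixed accuracy in trace distance, every tester needs $d^{\,2-O(1/\log\log d)}$ copies.
This holds for arbitrary collective measurements, and even if $A$ and $C$ are classical bits.
We also show that no exponent below two works at all accuracies when the alternative is defined through
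the conditional mutual information or the Petz recovery map. The proof constructs, for every $k$,
a Markov chain and a state at constant distance from all Markov chains
whose rotation-invariant moments agree exactly up to order $k$.
\end{abstract}

\noindent{\bf Keywords:} Quantum Markov Chain, Conditional Independence, Property Testing,
Moment Matching, Almost Commuting Matrices

\section{Introduction}

\subsection{Quantum Markov chains}

Let $\rho$ be a state on a finite-dimensional space $A\otimes B\otimes C$. Its conditional mutual information is
\[
I(A:C|B)_\rho=S(\rho_{AB})+S(\rho_{BC})-S(\rho_B)-S(\rho_{ABC}),
\]
where $S$ is the von Neumann entropy. It is nonnegative by the theorem of \citet{LR73}.
If it vanishes, then $\rho$ is called a {\it quantum Markov chain}, or a {\it Markov state}.
This is the quantum notion of conditional independence.
By the structure theorem of \citet{HJPW04}, $\rho$ is Markov if and only if
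\begin{equation}\label{eq:hjpw}
B=\bigoplus_j B_j^L\otimes B_j^R,\qquad
\rho=\bigoplus_j p_j\,\rho_{AB_j^L}\otimes\rho_{B_j^RC}
\end{equation}
for some orthogonal decomposition of $B$, some probabilities $p_j\ge0$ and some states on the factors.
Equivalently \citep{Petz86,HJPW04}, $\rho$ coincides with its Petz reconstruction
\[
\rho^{\rm Petz}=\rho_{BC}^{1/2}\,\rho_B^{-1/2}\,\rho_{AB}\,\rho_B^{-1/2}\,\rho_{BC}^{1/2}.
\]

Many basic properties of a state can be tested at a small fraction of the cost of learning it.
For example, tomography in dimension $D$ takes order $D^2$ copies \citep{OW16,HHJWY17},
while order $D$ copies suffice to test whether two states are equal \citep{BOW19}.
In this paper, we ask whether conditional independence admits a saving of this kind.

\subsection{The testing framework}\label{sec:framework}

Let $A$, $B$ and $C$ have dimensions $d_A\ge2$, $d$ and $d_C\ge2$. Denote by $\dist(\rho)$ the smallest
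trace distance $\frac12\|\rho-\sigma\|_{\rm tr}$ from $\rho$ to a Markov state $\sigma$.
A {\it tester} with $n$ copies is an arbitrary two-outcome measurement on $\rho^{\otimes n}$.
It must accept with probability at least $2/3$ if $\rho$ is Markov, and with probability at most $1/3$
if $\dist(\rho)\ge\eps$. Let $n^*(d,\eps)$ be the least $n$ for which a tester exists.
We are interested in the growth of $n^*(d,\eps)$ in $d$ when $d_A$, $d_C$ and $\eps$ are fixed.

\medskip\noindent The contributions of the paper are the following.
\begin{enumerate}
\item We determine the exponent of the problem. For every fixed $\eps$ below an absolute constant,
$n^*(d,\eps)=d^{\,2-o(1)}$ (Theorem~\ref{th:main}).
To our knowledge, the exponent was previously known only to lie between one and two.
\item The lower bound persists if $A$ and $C$ are classical bits and all eigenvalues of the state are of
the same order. Thus, the difficulty comes from the conditioning system alone.
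\item We treat the two other usual forms of the alternative, in which either
$I(A:C|B)_\rho$ or $\|\rho-\rho^{\rm Petz}\|_{\rm tr}$ is at least $\gamma$.
For these, no tester can use $g(\gamma)\,d^{\,2-\eta}$ copies, whatever the function $g$
and the constant $\eta>0$ (Theorem~\ref{th:cmi}).
\end{enumerate}

Section~\ref{sec:related} places the problem among earlier results, and Section~\ref{sec:notations} fixes notation.
Section~\ref{sec:construction} builds the two hypotheses.
Section~\ref{sec:theory} shows that they are hard to distinguish and states the theorems.
Section~\ref{sec:discussion} lists what remains open. All proofs are in Section~\ref{sec:appendix}.

\subsection{Background of the problem and related work}\label{sec:related}

The classical problem was solved by \citet{CDKS18}. For two bits and a conditioning variable with $d$ values,
the sample complexity at a fixed accuracy is of order $d^{6/7}$.
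\citet{Yu19} studied independence of quantum systems, and conditional independence in the case where the
conditioning system is classical. In these settings, the decomposition of $B$ in \eqref{eq:hjpw} is given in advance.
For a quantum $B$, it is unknown.

\citet{GY22} found, up to logarithmic factors, the cost of learning a state that is promised to be Markov,
which is quadratic in $d$. They also gave a tester for the alternative defined by the Petz reconstruction.
A lower bound for learning, however, does not imply one for testing.
For testing, a bound of order $d$ follows from the bound of \citet{OW15} for recognizing the maximally mixed state.
One takes $A$ and $C$ to be independent uniform bits, and puts the unknown state on $B$ when both bits equal one
and the maximally mixed state otherwise.

The forms of the alternative are not equivalent. Small conditional mutual information implies approximate
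recoverability \citep{FR15}, but it does not imply proximity to a Markov state \citep{ILW08,CSW12}.
A related failure is known in operator algebras. \citet{Ioana21} showed that two tuples of matrices
may almost commute with each other, in the normalized Hilbert--Schmidt norm,
and yet be far from all pairs of tuples that commute exactly. His proof uses quantum expanders.
Our Lemma~\ref{lem:far} is a version of this phenomenon for states, and we take the use of expanders from that work.
We give a complete proof, since we need a bound that is uniform under taking direct sums.

Matching moments is a standard route to lower bounds for symmetric properties of distributions \citep{Valiant11,WY16}.
Our Lemma~\ref{lem:indist} is a form of it for tuples of noncommuting matrices. It combines a Lindeberg
replacement with a second moment bound of the type used by \citet{OWa25}. For a single matrix, it is a statement
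about spectrum estimation, and we claim no priority for that case.
The step that connects these ingredients is Lemma~\ref{lem:correct}. It shows that Markov states obey
no polynomial identities, so that approximate agreement of moments can be turned into exact agreement.

\subsection{Notations}\label{sec:notations}

The operator, Frobenius and trace norms are $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_{\rm tr}$.
For an $r\times r$ matrix $X$, we write $\tau(X)=\Tr(X)/r$ and
\[
\|X\|_1=\|X\|_{\rm tr}/r,\qquad \|X\|_2=\|X\|_F/\sqrt r .
\]
An operator on some factors of a tensor product is extended by the identity on the other factors.
The commutator is $[X,Y]=XY-YX$, and $\calA'$ is the commutant of an algebra $\calA$.
The letter $\kappa$ stands for an absolute constant greater than one, whose value may change from line to line.
Constants with subscripts are fixed.

\section{Construction of the two hypotheses}\label{sec:construction}

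\subsection{Blocks and their moments}

A {\it block} of size $r$ is a tuple $\bF=(F_{ac})_{a,c\in\{0,1\}}$ of positive semidefinite $r\times r$ matrices
with $\sum_{a,c}\Tr F_{ac}=r$. It defines the state
\[
\rho(\bF)=\frac1r\sum_{a,c}\proj{a}\otimes F_{ac}\otimes\proj{c},
\]
in which $A$ and $C$ are classical bits. Direct sums and unitary conjugates of blocks are taken entry by entry.
We call $\bF$ Markov if $\rho(\bF)$ is Markov. By \eqref{eq:hjpw}, a block of the form $F_{ac}=x_a\otimes y_c$,
with positive semidefinite factors, is Markov. So are direct sums and unitary conjugates of Markov blocks.
The {\it flat} block $\bO_f$ has size $f$ and all four entries equal to $I/4$.

We regard the pairs $z=(a,c)$ as the letters of an alphabet. For a word $w=z_1\cdots z_l$, put
$w(\bF)=F_{z_1}\cdots F_{z_l}$, with the empty word giving $I$. The {\it moments} of $\bF$ up to order $k$ form the vector
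\[
M_k(\bF)=\big(\Tr w(\bF)\big)_{1\le|w|\le k}.
\]
They do not change under unitary conjugation, and they add under direct sums.
The definition makes sense for any tuple of four Hermitian matrices.
The vector $M_k(\bF)$ lies in the real linear space $\calV_k$ of complex functions $v$ on these words that are
invariant under cyclic shifts and turn into $\bar v$ when words are reversed.
We equip $\calV_k$ with the inner product $\langle u,v\rangle=\sum_w\overline{u(w)}\,v(w)$,
which is real, and with the corresponding norm.

\subsection{A block whose moments are nearly Markov}\label{sec:S}

We use the following consequence of the theorem of \citet{Hastings07} on random unitaries.
For every $q\ge q_0$, there are $q\times q$ unitaries $U_1,U_2$ such that the map
$\Phi(X)=\frac14\sum_{j=1}^2(U_jXU_j^*+U_j^*XU_j)$ satisfies
\begin{equation}\label{eq:expander}
\|\Phi(X)\|_2\le0.9\,\|X\|_2\quad\text{whenever}\quad\Tr X=0 .
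\end{equation}
Fix such a $q$ and consider the space
\[
\calQ\otimes\calL\otimes\calN\otimes\calN'\otimes\calL'\otimes\calQ',\qquad
\calQ=\calQ'=\CC^6,\quad \calL=\calL'=\CC^q,\quad \calN=\calN'=(\CC^2)^{\otimes q},
\]
of dimension $r_q=36q^24^q$. Let $X_j$ and $Z_j$ be the Pauli operators on the $j$-th qubit of $\calN$.
Let $Y_1,\dots,Y_4$ be the real and imaginary parts of $U_1$ and $U_2$, acting on $\calL$,
and let $Y_1',\dots,Y_4'$ be the same matrices acting on $\calL'$. Put
\[
Y_5=\sum_{j=1}^q\proj{j}_{\calL}\otimes Z_j,\qquad
Y_5'=\sum_{j=1}^q\proj{j}_{\calL'}\otimes X_j .
\]
These two operators fail to commute only where the indices in $\calL$ and $\calL'$ coincide.

Next, we pack each family of five operators into two matrices. Let $E_{gh}$, $0\le g,h\le5$, be the matrix units
on $\calQ$, and define
\begin{equation}\label{eq:xi}
t=\frac2{21}\sum_{g=0}^52^gE_{gg},\qquad
D=\sum_{g=1}^5E_{gg}\otimes Y_g,\qquad
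\xi=\frac12I+\frac1{32}\Big(D+\sum_{g=1}^5(E_{0g}+E_{g0})\Big).
\end{equation}
Then $\tau(t)=1$ and $\|\xi-I/2\|\le(1+\sqrt5)/32\le1/8$.
Define $t'$ and $\zeta$ by the same formulas, using $\calQ'$ and $Y_g'$. Put $T=tt'$ and
\[
\xi_1=\xi,\quad \xi_0=I-\xi,\quad \zeta_1=\zeta,\quad\zeta_0=I-\zeta,\qquad
x_a=t^{1/2}\xi_at^{1/2},\quad y_c=t'^{1/2}\zeta_c\,t'^{1/2}.
\]
Let $\tilde y_c$ be the operator obtained from $y_c$ by exchanging $\calN$ and $\calN'$. Our two blocks are
\begin{equation}\label{eq:SP}
S_{ac}=\frac{x_ay_c+y_cx_a}2=T^{1/2}\,\frac{\xi_a\zeta_c+\zeta_c\xi_a}2\,T^{1/2},\qquad
P_{ac}=x_a\tilde y_c .
\end{equation}
The middle factor in $S_{ac}$ is at least $\frac14-\frac18-\frac1{64}>0$. Moreover,
\begin{equation}\label{eq:marg}
\sum_{a,c}S_{ac}=\sum_{a,c}P_{ac}=T,\qquad
S_{10}+S_{11}=T^{1/2}\xi T^{1/2},\qquad S_{01}+S_{11}=T^{1/2}\zeta T^{1/2}.
\end{equation}
Since $\tau(T)=1$, both $\bS$ and $\bP$ are blocks of size $r_q$. The eigenvalues of $T$, $S_{ac}$ and $P_{ac}$
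lie in $[1/\kappa,\kappa]$. The block $\bP$ is Markov, because $x_a$ and $\tilde y_c$ act on different factors.
The next two lemmas show that $\bS$ resembles $\bP$ in its moments but is far from every Markov state.

\begin{lem}\label{lem:moments}
For every word $w$ of length $l\ge1$, one has $|\Tr w(\bS)-\Tr w(\bP)|\le\kappa^l\,r_q/q$.
If $l=1$, the two traces are equal.
\end{lem}

\begin{lem}\label{lem:far}
There is an absolute constant $\eps_1\in(0,1]$ such that $\dist\big(\rho(\bS^{\oplus m})\big)\ge\eps_1$
for all $q\ge q_0$ and all $m\ge1$.
\end{lem}

\begin{rem}{\bf Small conditional mutual information.}
Let $\phi(s)=s\log s$. For any block $\bF$, the conditional mutual information of $\rho(\bF)$ equals
\[
\sum_{a,c}\tau\phi(F_{ac})+\tau\phi\Big(\sum_{a,c}F_{ac}\Big)
-\sum_a\tau\phi\Big(\sum_cF_{ac}\Big)-\sum_c\tau\phi\Big(\sum_aF_{ac}\Big).
\]
Approximating $\phi$ uniformly by polynomials and applying Lemma~\ref{lem:moments}, we see that this quantity
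tends to zero for $\bS$ as $q\to\infty$. By Lemma~\ref{lem:far}, the distance to the Markov states does not.
\end{rem}

\subsection{A Markov block that absorbs errors}

Lemma~\ref{lem:moments} gives only approximate agreement, which a tester could exploit when $d$ is large.
We remove the error by means of a Markov block at which the map $M_k$ is open.

\begin{lem}\label{lem:correct}
For every $k\ge1$, there are a Markov block $\bK$ of size $r_*\le4^{k+1}$ and a radius $\varrho_k\ge\kappa^{-k}$
with the following property. If $v\in\calV_k$ satisfies $\|v\|\le\varrho_k$ and vanishes on the words of length one,
then there is a block $\bK'$ of size $r_*$ with
\[
M_k(\bK')=M_k(\bK)+v .
\]
The entries of $\bK$ and $\bK'$ have eigenvalues in $[1/32,1]$.
\end{lem}

\begin{rem}{\bf The role of the marginal on $B$.}
Lemma~\ref{lem:correct} depends on $\sum_{a,c}K_{ac}$ not being the identity. A block with $\sum_{a,c}F_{ac}=I$
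is Markov exactly when $F_{10}+F_{11}$ and $F_{01}+F_{11}$ commute and have product $F_{11}$.
Moments of order four detect this. For a general marginal, the corresponding identities
involve its inverse and are no longer polynomial.
\end{rem}

\subsection{The null and the alternative}

Put $\beta=\eps_1/8$, and let $\kappa_1$ be a large absolute constant, to be fixed below.

\begin{constr}\label{con:main}
{\bf The two hypotheses.}

\noindent{\bf Input:} the order $k\ge1$ and the dimension $d$.

\noindent{\bf 1:} Take $q=\lceil\kappa_1^k\rceil$ and form $\bS$ and $\bP$ by \eqref{eq:SP}.

\noindent{\bf 2:} Let $h$ be the least positive integer with $\|M_k(\bP)-M_k(\bS)\|\le h\varrho_k$.
Apply Lemma~\ref{lem:correct} with $v=(M_k(\bP)-M_k(\bS))/h$ to obtain $\bK'$.

\noindent{\bf 3:} Form the blocks $\bG=\bP\oplus\bK^{\oplus h}$ and $\bF=\bS\oplus\bK'^{\oplus h}$ of size $r=r_q+hr_*$.

\noindent{\bf 4:} For $d\ge r/\beta$, put $m=\lfloor(1-\beta)d/r\rfloor$ and $f=d-mr$.

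\noindent{\bf Output:} for each $d\times d$ unitary $U$, the states
\[
\rho_{\rm null}^U=\rho\big(U(\bG^{\oplus m}\oplus\bO_f)U^*\big),\qquad
\rho_{\rm alt}^U=\rho\big(U(\bF^{\oplus m}\oplus\bO_f)U^*\big).
\]
\end{constr}

By Lemma~\ref{lem:moments}, the vector $v$ in Step~2 vanishes on the words of length one, and
$\|M_k(\bP)-M_k(\bS)\|\le\kappa^kr_q/q$. Hence, $hr_*\le\kappa^kr_q/q$, with $\kappa$ independent of $q$.
We choose $\kappa_1\ge q_0$ so large that $hr_*\le\beta r_q$ for all $k\ge1$.
Then, for an absolute constant $\kappa_2>1$,
\begin{equation}\label{eq:props}
M_k(\bF)=M_k(\bG),\qquad r\le\exp(\kappa_2^k),\qquad
\beta d\le f\le2\beta d,\qquad mr_q\ge(1-3\beta)d .
\end{equation}

\section{Theoretical analysis}\label{sec:theory}

\subsection{Blocks with equal moments}

For a block $\bF$ of size $r$ and integers $m,f\ge1$ with $d=mr+f$, denote
\[
\bar\rho_n(\bF)=\int\rho\big(U(\bF^{\oplus m}\oplus\bO_f)U^*\big)^{\otimes n}\,dU,
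\]
where $dU$ is the Haar probability measure on the $d\times d$ unitaries.

\begin{lem}\label{lem:indist}
Let $\bF$ and $\bG$ be any blocks of size $r$ with $M_k(\bF)=M_k(\bG)$.
If $\theta=16r^4n/(df)$ is at most $1/2$, then
\[
\|\bar\rho_n(\bF)-\bar\rho_n(\bG)\|_{\rm tr}\le3m\,\theta^{(k+1)/2}.
\]
\end{lem}

For $k=1$, with $r$ fixed and $f$ proportional to $d$, the bound is small when $n\ll d$.
This is the threshold of \citet{OW15}. Each further matched moment brings the threshold closer to $d^2$.

\subsection{The number of copies for the trace distance alternative}

\begin{thm}\label{th:main}
There are positive absolute constants $\eps_0$, $\kappa_0$ and $d_0$ such that, for all $d_A,d_C\ge2$,
$d\ge d_0$ and $0<\eps\le\eps_0$,
\begin{equation}\label{eq:main}
d^{\,2-\kappa_0/\log\log d}\ \le\ n^*(d,\eps)\ \le\ \kappa_0\,d_A^2d_C^2\,d^2/\eps^2 .
\end{equation}
For $d_A=d_C=2$, the lower bound holds even under the promise that $A$ and $C$ are classical and that
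all eigenvalues of $\rho$ lie between $1/(\kappa_0d)$ and $\kappa_0/d$.
\end{thm}

The upper bound is that of tomography, and the lower bound is the new part.
In particular, $\log n^*(d,\eps)/\log d\to2$ for fixed $d_A$, $d_C$ and $\eps\le\eps_0$.

\subsection{The number of copies for the information and recovery alternatives}

\begin{thm}\label{th:cmi}
For every $\eta>0$, there are $\gamma>0$ and $d_1$ such that the following holds for all $d_A,d_C\ge2$ and $d\ge d_1$.
Suppose that a measurement on $n$ copies accepts every Markov state with probability at least $2/3$,
and accepts with probability at most $1/3$ every state for which both
\[
I(A:C|B)_\rho\ge\gamma\qquad\text{and}\qquad\|\rho-\rho^{\rm Petz}\|_{\rm tr}\ge\gamma .
\]
Then $n\ge d^{\,2-\eta}$.
\end{thm}

\section{Discussion}\label{sec:discussion}

We have shown that testing conditional independence given a quantum system has the same exponent,
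in the dimension of that system, as learning the whole state. For two bits, the exponent thus
rises from $6/7$ to $2$ when the conditioning variable becomes quantum.

Three questions are not settled here. First, the two sides of \eqref{eq:main} differ by a factor $d^{o(1)}$.
Our loss comes from the size of the blocks, which is doubly exponential in $k$, and we do not know whether it is needed.
Second, we have not determined the dependence on $\eps$, $d_A$ and $d_C$.
Third, the gap $\gamma$ in Theorem~\ref{th:cmi} depends on $\eta$, whereas $\eps_0$ in Theorem~\ref{th:main} is absolute.
Our results therefore leave open whether the exponent is below two for each fixed gap in the conditional mutual information.

\section{Appendix: proofs}\label{sec:appendix}

\subsection{Proof of Theorem~\ref{th:main}}

{\it Upper bound.} By \citet{OW16}, a state in dimension $D$ can be estimated to within $\eps/3$ in trace distance,
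with probability at least $2/3$, from $O(D^2/\eps^2)$ copies. Take $D=d_Add_C$, and accept
if the estimate is within $\eps/2$ of a Markov state.

\medskip\noindent{\it Reduction to bits.}
Embed the bits into $A$ and $C$. Consider the channels on $A$ and on $C$ that measure whether the system is in $|0\rangle$
and output the corresponding bit. They fix every state $\rho(\bF)$, they preserve the form \eqref{eq:hjpw},
and they do not increase the trace distance. Hence, in computing $\dist(\rho(\bF))$,
it suffices to consider Markov states of the form $\rho(\bW)$, and we may assume that $d_A=d_C=2$.

\medskip\noindent{\it The two hypotheses are admissible.}
Apply Construction~\ref{con:main}. Every state $\rho_{\rm null}^U$ is Markov. All eigenvalues of
$\rho_{\rm null}^U$ and $\rho_{\rm alt}^U$ lie in $[1/(\kappa d),\kappa/d]$.
We claim that
\begin{equation}\label{eq:altfar}
\dist(\rho_{\rm alt}^U)\ge\eps_0:=\eps_1/2 .
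\end{equation}
We may take $U=I$. Let $m'=\lceil d/r_q\rceil$. Embed $B$ isometrically into a space of dimension $m'r_q$,
so that the $m$ copies of $\bS$ in $\rho_{\rm alt}^I$ are matched with the first $m$ summands of $\bS^{\oplus m'}$.
Markov states remain Markov under the embedding.
Since $d\le m'r_q$, both $\rho_{\rm alt}^I$ and $\rho(\bS^{\oplus m'})$ dominate the positive operator
$(m/m')\rho(\bS^{\oplus m})$. By \eqref{eq:props} and $m'r_q\le(1+\beta)d$, their trace distance is at most
\[
1-\frac m{m'}\le1-\frac{1-3\beta}{1+\beta}\le4\beta=\frac{\eps_1}2 .
\]
Now \eqref{eq:altfar} follows from Lemma~\ref{lem:far} and the triangle inequality.

\medskip\noindent{\it Lower bound.}
Averaging the guarantees of a tester over $U$ gives $\|\bar\rho_n(\bF)-\bar\rho_n(\bG)\|_{\rm tr}\ge2/3$.
By Lemma~\ref{lem:indist}, either $\theta>1/2$ or $3d\,\theta^{(k+1)/2}\ge2/3$.
In both cases, $\theta\ge\frac29d^{-2/(k+1)}$. Since $f\ge\beta d$, we obtain
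\begin{equation}\label{eq:nk}
n\ge\frac{\beta}{72\,r^4}\;d^{\,2-2/(k+1)}\qquad\text{whenever}\quad d\ge r/\beta .
\end{equation}
Choose $k=\lfloor\log\log d/(2\log\kappa_2)\rfloor$. For large $d$, one has $k\ge1$ and, by \eqref{eq:props},
$r\le\exp(\sqrt{\log d})\le\beta d$. Since $\sqrt{\log d}=o(\log d/\log\log d)$,
inequality \eqref{eq:nk} gives the lower bound in \eqref{eq:main}. \qed

\subsection{Proof of Theorem~\ref{th:cmi}}

Fix $k$ with $2/(k+1)<\eta$. Then $\bS$ and $r$ do not depend on $d$.
Both $I(A:C|B)_\rho$ and $\|\rho-\rho^{\rm Petz}\|_{\rm tr}$ are invariant under unitaries on $B$
and under isometric embeddings of $A$ and $C$.
For a direct sum of blocks, each of them is the average of its values on the summands, weighted by their sizes.
For the first, this holds because the entropy of the weights cancels in the alternating sum.
For the second, it holds because the Petz reconstruction acts on each summand separately.

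Both quantities are nonnegative, and both are positive at $\rho(\bS)$, which is not Markov by Lemma~\ref{lem:far}.
By \eqref{eq:props}, the copies of $\bS$ have total weight at least $1-3\beta\ge1/2$ in $\rho_{\rm alt}^U$.
Let $\gamma$ be half of the smaller of the two values at $\rho(\bS)$. Then every $\rho_{\rm alt}^U$
satisfies both inequalities of the theorem. Hence, \eqref{eq:nk} applies, and its right side exceeds
$d^{\,2-\eta}$ for large $d$. \qed

\subsection{Proofs of the lemmas}

{\bf Proof of Lemma~\ref{lem:moments}.}
The only term of $\xi$ that acts on $\calN$ is the one containing $Y_5$, and the only such term of $\zeta$
is the one containing $Y_5'$. Furthermore,
\[
[Y_5,Y_5']=\sum_{j=1}^q\proj{j}_{\calL}\otimes\proj{j}_{\calL'}\otimes[Z_j,X_j],
\qquad\text{so that}\qquad \|[Y_5,Y_5']\|_1=2/q .
\]
Since $[x_a,y_c]=\pm T^{1/2}[\xi,\zeta]T^{1/2}$, we get $\|[x_a,y_c]\|_1\le\kappa/q$.

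Let $w=(a_1,c_1)\cdots(a_l,c_l)$, and put $x=x_{a_1}\cdots x_{a_l}$ and $y=y_{c_1}\cdots y_{c_l}$.
The matrix $w(\bS)$ is an average of products in which the factors of $x$ and those of $y$ are interleaved,
each in their own order. At most $l^2$ exchanges of neighbors bring such a product to $xy$.
All factors have norm at most $4$, so
\[
|\tau(w(\bS))-\tau(xy)|\le l^2\,4^{2l}\,\kappa/q .
\]
For $l=1$, the difference is zero by cyclicity of the trace.

The operator $x$ is a sum of operators on $\calQ\otimes\calL$ tensored with products of the $Z_j$.
Likewise, $y$ is a sum of operators on $\calL'\otimes\calQ'$ tensored with products of the $X_j$.
If $Z$ is a product of distinct $Z_j$ and $X$ is a product of distinct $X_j$, then $\tau(ZX)=\tau(Z)\tau(X)$,
since both sides vanish unless $Z=X=I$. Hence, $\tau(xy)=\tau(x)\tau(y)=\tau(w(\bP))$. \qed

\bigskip\noindent{\bf Proof of Lemma~\ref{lem:far}.}
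We identify $\bS^{\oplus m}$ with $\bS\otimes I_m$, and extend all operators of Section~\ref{sec:S} by $I_m$.
Let a Markov state be at trace distance $\eps\le1$ from $\rho(\bS^{\oplus m})$. We show that $\eps\ge1/\kappa$.

\medskip\noindent{\it Step 1: two commuting algebras.}
Measuring $A$ and $C$ preserves the form \eqref{eq:hjpw} and does not increase the distance.
So we may assume that the state is $\rho(\bW)$, where
\[
W_{ac}=\bigoplus_j L_{j,a}\otimes R_{j,c}\quad\text{on}\quad\bigoplus_jB_j^L\otimes B_j^R,
\qquad\sum_{a,c}\|W_{ac}-S_{ac}\|_1\le2\eps .
\]
We may also assume that all $L_{j,a}$ and $R_{j,c}$ are positive definite, since adding small multiples of the identity
to them and renormalizing changes $\eps$ by an arbitrarily small amount.
Let $\calA$ be the algebra of all operators $\bigoplus_jL_j\otimes I$.
Its commutant $\calA'$ consists of all operators $\bigoplus_jI\otimes R_j$.

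Put $W=\sum_{a,c}W_{ac}=\bigoplus_j(L_{j,0}+L_{j,1})\otimes(R_{j,0}+R_{j,1})$ and
\[
\hat\xi=W^{-1/2}(W_{10}+W_{11})W^{-1/2},\qquad\hat\zeta=W^{-1/2}(W_{01}+W_{11})W^{-1/2}.
\]
Then $0\le\hat\xi,\hat\zeta\le I$. The product form of $W$ shows that, for every real $s$,
\begin{equation}\label{eq:inalg}
W^{\ii s}\hat\xi\,W^{-\ii s}\in\calA,\qquad W^{\ii s}\hat\zeta\,W^{-\ii s}\in\calA' .
\end{equation}

\medskip\noindent{\it Step 2: the operators $Y_g$ are close to $\calA$.}
The inequality of \citet{PS70} states that $\|W^{1/2}-T^{1/2}\|_2^2\le\|W-T\|_1$ for positive matrices.
Here, the right side is at most $2\eps$. Also, $\|W^{1/2}\|_2=\|T^{1/2}\|_2=1$. By \eqref{eq:marg} and the Cauchy--Schwarz inequality,
\[
\|T^{1/2}(\hat\xi-\xi)T^{1/2}\|_1
\le\|T^{1/2}\hat\xi\,T^{1/2}-W^{1/2}\hat\xi\,W^{1/2}\|_1+2\eps\le2\sqrt{2\eps}+2\eps .
\]
Since $T\ge I/\kappa$ and $\|\hat\xi-\xi\|\le1$, it follows that
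\begin{equation}\label{eq:xiclose}
\|\hat\xi-\xi\|_2\le\|\hat\xi-\xi\|_1^{1/2}\le\kappa\,\eps^{1/4}.
\end{equation}

Let $s_l=2\pi l/(11\log2)$ for $l=0,\dots,10$, and let $\psi(\lambda)=\lambda^{2\ii s_l}$.
For all $\lambda>0$ and all eigenvalues $\mu$ of $T^{1/2}$, one has $|\psi(\lambda)-\psi(\mu)|\le\kappa|\lambda-\mu|$.
Indeed, $\mu\ge2/21$. If $\lambda\ge1/21$, the bound follows from the derivative of $\psi$,
and otherwise it follows from $|\psi|=1$.
Let $\Pi_\lambda$ and $\Pi'_\mu$ be the spectral projections of $W^{1/2}$ and $T^{1/2}$. Then
\begin{equation}\label{eq:modclose}
\|W^{\ii s_l}-T^{\ii s_l}\|_2^2=\sum_{\lambda,\mu}|\psi(\lambda)-\psi(\mu)|^2\,\tau(\Pi_\lambda\Pi'_\mu)
\le\kappa\|W^{1/2}-T^{1/2}\|_2^2\le\kappa\eps .
\end{equation}
By \eqref{eq:inalg}--\eqref{eq:modclose}, each of the eleven contractions
\[
\xi^{(l)}=T^{\ii s_l}\xi\,T^{-\ii s_l}
=\frac12I+\frac1{32}\Big(D+\sum_{g=1}^5\big(e^{-2\pi\ii gl/11}E_{0g}+e^{2\pi\ii gl/11}E_{g0}\big)\Big)
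\]
is within $\kappa\eps^{1/4}$, in the norm $\|\cdot\|_2$, of a contraction in $\calA$.
By Fourier inversion modulo $11$, the operators $D$, $E_{0g}$ and $E_{g0}$ are linear combinations of $I$ and the $\xi^{(l)}$,
with absolute coefficients. In addition,
\[
Y_g=E_{0g}DE_{g0}+\sum_{h=1}^5E_{h0}E_{0g}DE_{g0}E_{0h},\qquad g=1,\dots,5 .
\]
Thus, $Y_g$ is a fixed polynomial in the $\xi^{(l)}$. A fixed polynomial is Lipschitz in $\|\cdot\|_2$ on tuples of contractions.
Hence, each $Y_g$ is within $\delta=\kappa\eps^{1/4}$ of an element of $\calA$. Consequently,
\begin{equation}\label{eq:comm}
\|[Y_g,V]\|_2\le2\delta\qquad\text{for }g=1,\dots,5\text{ and every unitary }V\in\calA' .
\end{equation}

\medskip\noindent{\it Step 3: the operators $Z_j$ are close to $\calA$ on average.}
Fix a unitary $V\in\calA'$. Let $V_0$ be its normalized partial trace over $\calL$, tensored with the identity on $\calL$.
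Let $\Phi$ act on the factor $\calL$. It fixes $V_0$. By \eqref{eq:expander}, applied to each coefficient of $V-V_0$
in an orthogonal basis of operators on the other factors, $\|\Phi(V-V_0)\|_2\le0.9\|V-V_0\|_2$. Therefore,
\[
\|V-V_0\|_2\le10\,\|V-\Phi(V)\|_2\le10\max_{j=1,2}\|[U_j,V]\|_2\le40\,\delta .
\]
Together with \eqref{eq:comm}, this gives $\|[Y_5,V_0]\|_2\le82\,\delta$. Since $V_0$ acts trivially on $\calL$,
\[
\|[Y_5,V_0]\|_2^2=\frac1q\sum_{j=1}^q\|[Z_j,V_0]\|_2^2 .
\]
Replacing $V_0$ by $V$, we get $q^{-1}\sum_j\|[Z_j,V]\|_2^2\le\kappa\delta^2$.

Let $\bar Z_j$ be the average of $VZ_jV^*$ over the Haar measure on the unitary group of $\calA'$.
It is a contraction that commutes with $\calA'$. By convexity,
\[
\frac1q\sum_{j=1}^q\|Z_j-\bar Z_j\|_2^2\le\kappa\delta^2 .
\]

\medskip\noindent{\it Step 4: conclusion.}
Steps 2 and 3 apply equally to $\zeta$, $Y_g'$ and $X_j$, with $\calA$ and $\calA'$ interchanged.
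They give contractions $\bar X_j\in\calA'$ with $q^{-1}\sum_j\|X_j-\bar X_j\|_2^2\le\kappa\delta^2$.
Hence, there is one index $j$ for which $\|Z_j-\bar Z_j\|_2+\|X_j-\bar X_j\|_2\le\kappa\delta$.
The operators $\bar Z_j$ and $\bar X_j$ commute, while $Z_j$ and $X_j$ are anticommuting unitaries. So
\[
2=\|[Z_j,X_j]\|_2\le2\|Z_j-\bar Z_j\|_2+2\|X_j-\bar X_j\|_2\le\kappa\,\eps^{1/4}.
\]
None of the constants depends on $q$ or $m$, which proves the lemma. \qed

\bigskip\noindent{\bf Proof of Lemma~\ref{lem:correct}.}
{\it Step 1: the block.}
Let $\calF$ be the space with orthonormal basis $e_u$, indexed by the binary words $u$ of length at most $k$,
including the empty word. For $a\in\{0,1\}$, let $\ell_ae_u=e_{au}$ if $|u|<k$, and $\ell_ae_u=0$ if $|u|=k$. Put
\[
b_a=\frac12I+\frac18(\ell_a+\ell_a^*),\qquad K_{ac}=b_a\otimes b_c .
\]
Then $\frac14I\le b_a\le\frac34I$ and $\tau(b_a)=\frac12$. Hence, $\bK$ is a Markov block of size
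$r_*=(2^{k+1}-1)^2$, and its entries have eigenvalues in $[1/16,9/16]$.

\medskip\noindent{\it Step 2: there are no polynomial identities.}
For a noncommutative polynomial $p$, let $|p|$ be the sum of the moduli of its coefficients.
We claim that every $p$ of degree at most $k$ in the four letters satisfies
\begin{equation}\label{eq:noid}
|p|\le\kappa^k\,\|p(\bK)\|_F .
\end{equation}
For $|u|<k$, one has $e_{au}=(8b_a-4I)e_u-\ell_a^*e_u$, where $\ell_a^*e_u$ is either zero or a basis vector
of length $|u|-1$. By induction, $e_u=\pi_u(b_0,b_1)e_\emptyset$ for a polynomial $\pi_u$ of degree at most $|u|$
with $|\pi_u|\le13^{|u|}$.
Thus, the linear map $\Gamma:\pi\mapsto\pi(b_0,b_1)e_\emptyset$, from two-letter polynomials of degree at most $k$
to $\calF$, is onto. The two spaces have the same dimension, so $\Gamma$ is invertible.
Its inverse has norm at most $13^k$ with respect to the sums of moduli of coordinates.

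Now identify the word $(a_1,c_1)\cdots(a_l,c_l)$ with $(a_1\cdots a_l)\otimes(c_1\cdots c_l)$.
Distinct words give distinct basis tensors, and
$p(\bK)(e_\emptyset\otimes e_\emptyset)=(\Gamma\otimes\Gamma)\,p$.
Therefore, $|p|\le13^{2k}\sqrt{r_*}\,\|p(\bK)\|_F$, which is \eqref{eq:noid}.

\medskip\noindent{\it Step 3: the differential is onto.}
Let $J$ be the differential of $M_k$ at $\bK$. It maps tuples $\bH=(H_z)$ of Hermitian matrices,
with the norm $\|\bH\|_F^2=\sum_z\|H_z\|_F^2$, to $\calV_k$. For $u\in\calV_k$, cyclic invariance gives
\[
\langle u,J\bH\rangle=\sum_z\Tr\big(H_z\,p_z(\bK)\big),\qquad
p_z=\sum_{0\le|w|\le k-1}(|w|+1)\,\overline{u(zw)}\;w .
\]
The matrices $p_z(\bK)$ are Hermitian, by the symmetries of $u$. Hence, $J^*u=(p_z(\bK))_z$.
By \eqref{eq:noid},
\[
\|u\|\le\sum_z|p_z|\le\kappa^k\|J^*u\|_F .
\]
So $J$ is onto, and $J^+=J^*(JJ^*)^{-1}$ is a right inverse of norm at most $\kappa^k$.

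\medskip\noindent{\it Step 4: solving the equation.}
Write $M_k(\bK+\bH)=M_k(\bK)+J\bH+N(\bH)$. Suppose that $\|\bH\|_F\le1/32$.
Each coordinate of $N(\bH)$ is a sum of at most $2^k$ traces of products of contractions,
and each product has at least two factors from $\bH$. Each such trace is at most $\|\bH\|_F^2$ in modulus.
There are fewer than $4^{k+1}$ coordinates, so $\|N(\bH)\|\le\kappa^k\|\bH\|_F^2$.

Let $\kappa_3$ be a constant that serves in the bounds for both $J^+$ and $N$, and put $\varrho_k=\kappa_3^{-3k}/64$.
If $\|v\|\le\varrho_k$ and $\|y\|\le2\varrho_k$, then $\|J^+y\|_F\le1/32$ and
\[
\|v-N(J^+y)\|\le\varrho_k+4\kappa_3^{3k}\varrho_k^2\le2\varrho_k .
\]
By Brouwer's theorem, the map $y\mapsto v-N(J^+y)$ has a fixed point $y$ in the ball of radius $2\varrho_k$ in $\calV_k$.
The tuple $\bK'=\bK+J^+y$ satisfies $M_k(\bK')=M_k(\bK)+v$. Its entries have eigenvalues in $[1/32,1]$.
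They have the same traces as the entries of $\bK$, because $v$ vanishes on the words of length one.
Hence, $\bK'$ is a block. \qed

\bigskip\noindent{\bf Proof of Lemma~\ref{lem:indist}.}
{\it Step 1: one replacement.}
We replace the $m$ copies of $\bF$ by copies of $\bG$ one at a time. After averaging over $U$,
the order of the summands is irrelevant. So it suffices to show that each replacement of
$\bR\oplus\bF\oplus\bO_f$ by $\bR\oplus\bG\oplus\bO_f$, where $\bR$ is a block of size $(m-1)r$,
changes the averaged $n$-fold power by at most $3\theta^{(k+1)/2}$ in trace norm.

Let $B_0$ be the subspace of dimension $r+f$ that carries the last two summands.
By invariance of the Haar measure, we may first average over the unitaries of $B_0$.
The remaining average over $U$ cannot increase the trace norm, and we omit it.

Put $\rho_0=\rho(\bR\oplus\bO_{r+f})$ and $D_z=F_z-I/4$. After a Haar random rotation of $B_0$,
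the state of $\bR\oplus\bF\oplus\bO_f$ becomes $\rho_0(I+\Lambda_F)$, where
\[
\Lambda_F=4\sum_z\proj{z}_{AC}\otimes VD_zV^*
\]
and $V:\CC^r\to B_0$ is a Haar random isometry. Here, we use that $\rho_0$ acts as the scalar $1/(4d)$
on $A\otimes B_0\otimes C$. Define $\Lambda_G$ in the same way.
Both operators are Hermitian, and $\Tr(\rho_0\Lambda_F)=\Tr(\rho_0\Lambda_G)=0$ for every $V$.

\medskip\noindent{\it Step 2: an orthogonal expansion.}
We have to bound $\|\rho_0^{\otimes n}\,\Xi\|_{\rm tr}$, where
\[
\Xi=\EE(I+\Lambda_F)^{\otimes n}-\EE(I+\Lambda_G)^{\otimes n}=\sum_{\Omega\subseteq\{1,\dots,n\}}\Xi_\Omega .
\]
Here, $\Xi_\Omega$ is the operator $\Delta_l=\EE\Lambda_F^{\otimes l}-\EE\Lambda_G^{\otimes l}$, with $l=|\Omega|$,
placed on the copies in $\Omega$. If $\Omega\ne\Omega'$, then some copy belongs to exactly one of the two sets.
That copy contributes a factor $\Tr(\rho_0\Lambda_F)$ or $\Tr(\rho_0\Lambda_G)$, and so
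$\Tr(\rho_0^{\otimes n}\Xi_\Omega\Xi_{\Omega'})=0$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:chi}
\|\rho_0^{\otimes n}\,\Xi\|_{\rm tr}^2\le\Tr\big(\rho_0^{\otimes n}\,\Xi^2\big)
=\sum_{l=1}^n\binom nl\Tr\big(\rho_0^{\otimes l}\Delta_l^2\big).
\end{equation}

\medskip\noindent{\it Step 3: the terms with $l\le k$ vanish.}
By Schur--Weyl duality, averaging an operator on $B_0^{\otimes l}$ over simultaneous unitary conjugations
projects it orthogonally onto the span of the permutations of the factors.
Hence, $\EE\,(VD_{z_1}V^*\otimes\cdots\otimes VD_{z_l}V^*)$ is determined by the traces of
$VD_{z_1}V^*\otimes\cdots\otimes VD_{z_l}V^*$ against these permutations.
Each such trace is a product of traces of words of length at most $l$ in the matrices $D_z$.
These are determined by $r$ and $M_l(\bF)$. Therefore, $\Delta_l=0$ for $l\le k$.

\medskip\noindent{\it Step 4: the remaining terms.}
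Let $V'$ be an independent copy of $V$, and let $\Lambda_F'$ be the corresponding operator.
Since $\|D_z\|\le r$,
\[
|\Tr(\rho_0\Lambda_F\Lambda_F')|=\frac4d\,\Big|\sum_z\Tr\big(D_zV^*V'D_zV'^*V\big)\Big|
\le\frac{16r^2}d\,\|V^*V'\|_F^2 .
\]
Each entry of $V^*V'$ is distributed as a coordinate of a uniform unit vector in $\CC^{r+f}$.
The $2l$-th absolute moment of such a coordinate is $l!\,(r+f-1)!/(r+f+l-1)!\le l!/f^l$.
By Minkowski's inequality, $\EE\|V^*V'\|_F^{2l}\le r^{2l}\,l!/f^l$. Thus,
\[
\Tr\big(\rho_0^{\otimes l}(\EE\Lambda_F^{\otimes l})^2\big)
=\EE\big(\Tr(\rho_0\Lambda_F\Lambda_F')\big)^l\le l!\,\Big(\frac{16r^4}{df}\Big)^l .
\]
The same bound holds for $\bG$, so $\Tr(\rho_0^{\otimes l}\Delta_l^2)$ is at most four times the right side.
Since $\binom nl\,l!\le n^l$ and $\theta\le1/2$, the sum in \eqref{eq:chi} is at most
$4\sum_{l>k}\theta^l\le8\,\theta^{k+1}$. Taking the square root and summing over the $m$ replacements completes the proof. \qed

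\end{document}
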